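\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\br}[1]{\llbracket #1\rrbracket}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fb}{\mathfrak b}
\newcommand{\sH}{\mathsf H}
\newcommand{\sN}{\mathsf N}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{A Kakeya estimate under the polynomial Wolff axioms\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

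\begin{document}
\maketitle

\begin{abstract}
A family of $\delta$-tubes in $\R^n$ obeys the polynomial Wolff axioms if no semialgebraic set of bounded complexity contains more tubes than its volume allows. Guth and Zahl conjectured that the union of such a family has essentially the largest possible volume. This volume estimate is proved here for every $n$, for densely shaded tubes, and also for tubes around polynomial curves. No assumption is made on the directions of the tubes, and stickiness is not assumed. The proof is an induction on dimension, which shows that the points reachable along chains of tubes fill a semialgebraic set. It also gives a proof of the Kakeya set conjecture that does not pass through local smoothing.
\end{abstract}

\section{Introduction}

\subsection{Background}
The Kakeya set conjecture states that a compact subset of $\R^n$ with a unit segment in each direction has dimension $n$. Wang and Zahl~\cite{WZ} proved it in $\R^3$, and in all dimensions it follows from the local smoothing theorem announced by OpenAI~\cite{OAI}. The incidence-geometric approach runs from Wolff's hairbrush~\cite{Wolff}, through the sticky, plany and grainy structure of Katz, {\L}aba and Tao~\cite{KLT}, to Kulkarni's planebrush bound $0.6037\,n+O(1)$ for sticky sets~\cite{Kul}. Behind it lies a question that does not mention directions: what can make a union of tubes small?

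In $\R^3$ the only cause is clustering in convex sets~\cite{WZ}. In $\R^4$ the lines in a quadric give a second cause. Guth and Zahl~\cite{GZ} therefore introduced the polynomial Wolff axioms, which forbid clustering in semialgebraic sets. They conjectured that these axioms force the union to have nearly full volume, and they proved an estimate at dimension $3+1/40$ in $\R^4$; see~\cite{RC} for recent work in that dimension. Katz and Rogers~\cite{KR} showed that tubes with separated directions obey the axioms up to a factor $\delta^{-\varepsilon}$.

The conjecture of Guth and Zahl is thus stronger than the Kakeya set conjecture, and it is sensitive to the field. Dvir's theorem~\cite{Dvir} holds over every finite field, whereas Heisenberg surfaces violate the three-dimensional Wolff-axiom estimate over every finite field that is not prime~\cite{EH}. To the best of our knowledge the conjecture was open for every $n\ge4$.

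\subsection{Notation}
A \emph{$\delta$-tube} is the $\delta$-neighborhood of a unit segment in a fixed ball of $\R^n$. A \emph{shading} of a family $\T$ of tubes is a choice of measurable sets $Y(T)\subseteq T$. The \emph{complexity} of a semialgebraic set is the least total degree of the polynomials in a description of it. Lebesgue measure is written $|\cdot|$.

\subsection{Main results}
\begin{definition}
A family $\T$ of $\delta$-tubes obeys the \emph{polynomial Wolff axioms} with complexity $E$ and constant $K$ if every semialgebraic set $S$ of complexity at most $E$ contains at most $K|S|\delta^{1-n}$ tubes of $\T$.
\end{definition}

\begin{theorem}\label{thm:main}
For each $n\geq2$ there is $E$ with the following property. For every $\varepsilon>0$ there are $\eta,\delta_0>0$ such that, if $\delta\le\delta_0$, if $\T$ obeys the polynomial Wolff axioms with complexity $E$ and constant $K\le\delta^{-1/\varepsilon}$, and if $|Y(T)|\ge\delta^\eta|T|$ for all $T\in\T$, then
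\[\Big|\bigcup_{T\in\T}Y(T)\Big|\ \ge\ \delta^{\varepsilon}K^{-1}\sum_{T\in\T}|T|.\]
The same holds for $\delta$-neighborhoods of graphs $\{(t,\gamma(t)):0\le t\le1\}$ of polynomials with bounded coefficients and degree at most $D_0$. The constants then depend also on $D_0$.
\end{theorem}

Together with~\cite{KR} and the usual discretization, this gives the following statement. Neither~\cite{WZ} nor~\cite{OAI} is used in the proof.

\begin{corollary}
Every Besicovitch set in $\R^n$ has Hausdorff dimension $n$.
\end{corollary}

Theorem~\ref{thm:main} is the volume statement in~\cite[Conjecture~1.1]{GZ}. That conjecture also contains a maximal function estimate, which asks for the sharp dependence on the density of the shading. The maximal estimate is not proved here. The proof gives no effective value for $\eta$.

\subsection{Outline}
Call a semialgebraic set a cell if the union of the tubes is dense in it. Theorem~\ref{thm:J} says that any cells through a typical point lie in a common cell. It is proved by induction on the dimension, and then only one coordinate can fail to be filled. The tubes are lengthened gradually, and the class of points connected by chains of tubes is followed as it grows.

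Sections~\ref{sec:cells} and~\ref{sec:systems} set up the language. Section~\ref{sec:windows} shows that nothing is lost while the class grows quickly. Section~\ref{sec:hol} studies two families of curves that act rigidly on fibers; this is the sum-product part of the argument. Section~\ref{sec:proof} reduces slow growth to that situation and completes the proof.

Several ideas are borrowed. Organizing a Kakeya problem by the sets into which its tubes cluster comes from~\cite{WZ}, and closed paths among grains go back to~\cite{KLT} and the Katz--Tao program. Lemma~\ref{lem:KR} is the Jacobian argument of~\cite{KR}. Lemma~\ref{lem:alg} is a dimension count in the style of~\cite{Dvir,CM}, modelled on the algebraicity of leaves covered by rational curves~\cite{KST}. Lemma~\ref{lem:abelian} is in the spirit of the inverse theorems of Bourgain~\cite{Bou} and Hochman~\cite{Hoch}.

\section{Dimension and cells}\label{sec:cells}

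\subsection{Coarse dimension}
The argument takes place at an infinitesimal scale, where pigeonholing is unnecessary. Work in a highly saturated elementary extension of the superstructure over $\R$, and call its elements \emph{parameters}. Fix an infinite real $\lambda$ and put $\br a=\operatorname{st}(\log|a|/\log\lambda)$. A \emph{variable} is a finite tuple whose entries are reals or elements of definable hyperfinite sets of size $\lambda^{O(1)}$. Sets of such tuples carry the product of Lebesgue and counting measure. For a countable set $A$ of parameters let
\[h(a\mid A)=\inf\{\br{|X|}: a\in X,\ X\text{ definable over }A\text{ and }\lambda\},\qquad I(a;B\mid A)=h(a\mid A)-h(a\mid A,B).\]
We write $H$ for $h$ if $a$ is discrete, and call $a$ and $B$ \emph{independent} over $A$ if $I(a;B\mid A)=0$. A point $y$ of the unit cube is \emph{generic} over $A$ if $h(y\mid A)=0$.

This is Hrushovski's coarse dimension~\cite{Hru,BB}, which behaves like entropy divided by $\log\lambda$. Fubini's theorem and saturation give the following facts.
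\begin{enumerate}[(D1)]
\item $h(a,b\mid A)=h(a\mid A)+h(b\mid A,a)$. So $I$ is nonnegative, is symmetric on variables, and obeys the chain rule.
\item There is an internal set $X$ of realizations of the type of $a$ over $A$ with $\br{|X|}=h(a\mid A)$. Every internal set $X'$ has an element $a'$ with $h(a'\mid A,X')=\br{|X'|}$. In particular, $a$ has a \emph{copy} over $A$, that is, a realization of the same type, independent over $A$ of any given parameters.
\item If $y$ is a discrete function of $a$ and $I(a;b\mid y)=0$, then $b$ may be replaced by $f(y)$, where the function $f$ is a parameter independent of $a$. (Take a set of realizations of $(a,b)$ and choose each $f(y)$ at random.)
\end{enumerate}
A new variable is always taken independent of all others, given the data from which it is constructed. All statements are relative to a suppressed base of parameters.

It will be necessary to change $\lambda$. For this reason every object from now on is a \emph{sequence} of such objects, $\lambda$ included, and every numerical quantity is a limit along a fixed ultrafilter. Each term of a polynomial or semialgebraic set has standard degree. The degree may grow along the sequence unless it is called bounded. Since each term of $\lambda$ is infinite, constants that depend on degrees are invisible. Write $a\lesssim b$ if $\br{a/b}\le0$, and $a\approx b$ if also $b\lesssim a$. Inclusions of convex bodies are understood up to a factor $\approx1$. A subset is \emph{dense} if its relative measure is $\approx1$, and \emph{few} means $\approx1$ many. Diagonalization gives a fourth fact.
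\begin{enumerate}[(D4)]
\item If a construction succeeds with error $\eta$ for each $\eta>0$, then it succeeds with error $0$. If an inequality holds for all sequences, then it holds uniformly, with vanishing error, for their terms.
\end{enumerate}

\subsection{Boxes and cells}
A \emph{box} in $\R^d$ is the image of the unit cube under a map
\[\phi_i(y)=P_i(y_1,\dots,y_{i-1})+w_iy_i\qquad(1\le i\le d),\]
where the $P_i$ are polynomials and the \emph{widths} $w_i$ are positive. The inverse of $\phi$ is polynomial and gives the \emph{normalized coordinates}. Coefficients are rounded, so that boxes are discrete variables.

\begin{definition}
A point $x\in\R^d$ is \emph{full} over $A$, and $A$ is a \emph{cell} for $x$, if $x$ lies in a semialgebraic set $S$ with $\br{|S|}=h(x\mid A)$. Here $S$ must be definable from $A$ and a variable that is independent of $x$ over $A$.
\end{definition}

\begin{lemma}\label{lem:cell}
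Let $x$ be full over $A$.
\begin{enumerate}[(a)]
\item The set $S$ can be taken to be a box $B$. If $\br{|x|}<\infty$ and $h(x\mid A)$ is finite, then for each $\eta>0$ there is a box $B'$ of bounded degree with $I(x;B'\mid A)\le\eta$, in which $x$ is full over $(A,B')$.
\item Let $S'\ni x$ be semialgebraic and defined by variables independent of $x$ over $A$. In the normalized coordinates of $B$, the set $S'$ contains a cube of side $\approx1$ about $x$. If $S$ fills a proportion $\lambda^{-s}$ of some other box, then in the coordinates of that box $S$ contains a cube of side $\approx\lambda^{-s}$ about $x$.
\item If $f$ is a polynomial map that is a submersion at $x$, then $f(x)$ is full over $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
The $\rho$-neighborhood of the boundary of a semialgebraic subset of the unit cube has measure $\lesssim\rho$~\cite{Won}. This proves (b).

For (a), use induction on $d$. By cylindrical decomposition, $x$ lies in a band $g<x_d<g+w$ contained in $S$, and we may restrict to the base points at which $w$ has about the same size as at $x$. The projection of $x$ is full in this base, hence in a box with chart $\phi'$. Let $\eta>0$. By monotonicity along coordinate lines, outside a semialgebraic set of measure $\lesssim\lambda^{-\eta}$ the function $g\circ\phi'$ is smooth, with derivatives of order $k$ bounded by $\lambda^{k\eta}\sup|g|$. The generic point avoids a neighborhood of that set. On a subcube of side $\lambda^{-2\eta}$, a Taylor polynomial therefore approximates $g\circ\phi'$ within $w$. This gives a box at a cost $O(\eta)$ in information, and (D4) removes the cost. For the second claim, cut the cube into cubes of side $\lambda^{-\eta/d}$ and truncate the Taylor series of the $P_i$, using Markov's inequality.

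For (c), let $J$ be the largest maximal minor of $D(f\circ\phi)$ at $\phi^{-1}(x)$. Conditioning on the other coordinates gives $h(f(x)\mid A)\ge\br J$. The image of the set where all these minors are $\lesssim J$ has measure $\lesssim J$, by the area formula applied to a semialgebraic section.
\end{proof}

Part (b) will be used without comment to shrink boxes, at no cost in information, until inclusions between them hold literally. The maps between their normalized coordinates then have derivatives $\lesssim1$, by Markov's inequality.

Write $x=(t,z)$ with $t=x_1$. A \emph{tube over $t$} is a box $\{(t,\gamma(t)+rv)\}$, where $t$ ranges over an interval and $v$ over the unit cube. Let $\fl t$ denote rounding at a scale much finer than all others in use. If $A$ is a cell, then so is $(A,\fl t)$. It is called a \emph{slice}, and its box is a product.

\begin{lemma}\label{lem:KR}
Let $\mathcal S$ be a semialgebraic family of polynomial curves $\gamma:\R\to\R^{d-1}$ of degree at most $D_0$, and let $\mathcal S_t=\{\gamma(t):\gamma\in\mathcal S\}$. Let $k=(d-1)D_0$, and let $\ell_i$ be the Lagrange basis for distinct nodes $t_0,\dots,t_k$. Then $|\mathcal S_t|\lesssim\sum_i|\ell_i(t)||\mathcal S_{t_i}|$.
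\end{lemma}
\begin{proof}
Choose semialgebraically a curve $\gamma_z$ with $\gamma_z(t)=z$ for each $z\in\mathcal S_t$. The Jacobian $J(s,z)$ of $z\mapsto\gamma_z(s)$ is a polynomial of degree at most $k$ in $s$, so $1=J(t,z)\le\sum|\ell_i(t)||J(t_i,z)|$. Integrate in $z$ and use the area formula with bounded multiplicity.
\end{proof}

\section{Connected systems}\label{sec:systems}

\subsection{The joining theorem}
A \emph{system} consists of a variable $\Omega$, a point $x\in\R^d$ that is a function of $\Omega$, and finitely many functions $M$ of $\Omega$ called \emph{moves}. Variables used as moves are adjoined to $\Omega$. A variable $V$ is \emph{closed under $M$} if $I(\Omega;V\mid M)=0$, and \emph{closed} if this holds for all moves. Conditioning on a closed variable preserves the moves that are cells. A \emph{step over $M$} replaces $\Omega$ by a copy over $M$ that is independent over $M$ of the earlier data. The inequality
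\[I(\Omega;V\mid M)\le I(\Omega;U\mid M)+I(\Omega;V\mid M,U)\]
is used constantly. It shows that $V$ is closed under $M$ if $V$ is closed under a variable $U$ that is closed under $M$.

\begin{theorem}[$\mathrm J(d)$]\label{thm:J}
Let $x\in\R^d$ with $\br{|x|}<\infty$, and let $A_1,\dots,A_k$ be cells for $x$ with $h(x\mid A_i)$ finite. Then $x$ is full over some variable that is closed under $x$ and under every $A_i$.
\end{theorem}

For $d=1$, round $x$ at the length of the longest interval. \emph{From now on $d\ge2$, and Theorem~\ref{thm:J} is assumed in dimensions less than $d$.} By Lemma~\ref{lem:cell}(a) and (D4), it suffices to treat \emph{standard} systems. Their moves are $x$ and boxes of degree at most $D_0$ in which $x$ is full.

A box can be exchanged for a tube and a slice. Add to $x$ a generic vector of very small length, which changes no fullness statement. Then $x$ is full in a tube $X$ around a first coordinate line of the box. Conversely, if $A$ is a cell and $I(t;X\mid A)=0$, then
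\begin{equation}\label{eq:tubeslice}
I(\Omega;V\mid A)\le I(\Omega;V\mid X,A)+I(\Omega;V\mid A,\fl t).
\end{equation}
So a variable closed under the tube and the slice is closed under $A$.

\subsection{Polynomials}
Fix $D$ large in terms of $d$ and $D_0$. Let $\mathcal P$ be the space of polynomials of degree at most $D$, and let $v(x)\in\mathcal P^*$ be evaluation at $x$. Let $\cE(A)$ be an $A$-definable symmetric ellipsoid containing $v(x)$, with $F(A)=\br{|\cE(A)|}$ as small as possible. Put $\|Q\|_A=\br{\sup_{\cE(A)}|Q|}$, and $\|Q\|_x=\br{Q(x)}$. Cutting $\cE(A)$ by a slab shows that $\|Q\|_A=\br{Q(x)}$ if $Q$ is definable over $A$. Similarly $0\le\|Q\|_A-\|Q\|_{A,A'}\le F(A)-F(A,A')$.

Call $A$ \emph{tight} if
\[\|Q\|_A\le\br{Q(x)}+DD_0\,I(\Omega;A'\mid A)\]
for every variable $A'$ and every $Q\in\mathcal P$ definable over $(A,A')$. The multivariate Remez inequality~\cite{BG} says that the moves of a standard system are tight. If $M$ is tight and $V$ is closed under $M$, then
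\begin{equation}\label{eq:same}
\br{Q(x)}=\|Q\|_M\ \text{ for all $Q$ definable over $V$},\qquad\text{so}\qquad \cE(M)\subseteq\cE(V).
\end{equation}

\begin{lemma}[Closure]\label{lem:closure}
Suppose that the moves are tight and that $I(\Omega;V)$ is bounded over closed $V$. Then there is a closed variable $W$ over which the system is \emph{connected}: every $V$ that is closed over $W$ has $I(\Omega;V\mid W)=0$ and $F(W,V)=F(W)$. This \emph{closure} $W$ is tight.
\end{lemma}
\begin{proof}
Adjoin closed variables successively, each achieving at least half of the possible gain in $I$ and in $-F$, and diagonalize. This can be done for all $D$ at once.

Let $Q$ be definable over $(W,A)$. Take steps $\Omega_0=\Omega,\Omega_1,\dots$ over $W$. A step over $M$ lowers $I(\Omega_j;A\mid W)$ by $l_j=I(\Omega_j;A\mid W,M)$. By tightness of $M$, it raises $\br{Q(x_j)}$ by at most $DD_0l_j$. Always use the move with the largest $l_j$. Then $\sum l_j\le I(\Omega;A\mid W)$, so $l_j\to0$. By connectedness and (D4), the value of $F(W,A)$ at $\Omega_j$ tends to $F(W)$. Hence $\br{Q(x_j)}\to\|Q\|_W$.
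\end{proof}

The conclusion persists if each move is tight either for $x$ or for a second point $x'$, and one move is tight for both: insert a step over that move after every step. When moves have been adjoined to $\Omega$, only the information about the original $\Omega$ is maximized. Theorem~\ref{thm:J} is equivalent to the statement that $x$ is full over the closure of every standard system.

Define the logarithmic widths and volume
\[\tau_i(A)=\inf\{\|Q\|_A-\|\partial_iQ\|_A:\ Q\in\mathcal P\text{ depends only on }x_1,\dots,x_i\},\qquad\vol(A)=\sum_i\tau_i(A).\]
They can only decrease when $A$ is enlarged. Choose extremal $Q_i$ definable over $A$. Then $x$ lies in the set
\begin{equation}\label{eq:hull}
\{x':\ |Q_i(x')|\lesssim|Q_i(x)|,\ \ |\partial_iQ_i(x')|\gtrsim|\partial_iQ_i(x)|\ \text{ for all }i\},
\end{equation}
whose sections in $x_i$ have length $\lesssim\lambda^{\tau_i}$. So $h(x_i\mid x_1,\dots,x_{i-1},A)\le\tau_i(A)$.

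\begin{lemma}[Tight cells are algebraic]\label{lem:alg}
If $A$ is tight and $x$ is full over $A$ in a box with widths $w_i$, then $\tau_i(A)=\br{w_i}$ for all $i$.
\end{lemma}
\begin{proof}
Suppose that $\tau_i\ge\br{w_i}+s$ with $s>0$. Shrink the box so that $v(\cdot)\in\cE(A)$ on it. If $Q$ depends only on $x_1,\dots,x_i$ and $\|Q\|_A=0$, then $Q\circ\phi$ has all derivatives $\lesssim1$, and $|\partial_{y_i}(Q\circ\phi)|\lesssim\lambda^{-s}$. Let $m=2iDD_0$. Let $A'$ consist of the box and the rounding of $(y_1,\dots,y_{i-1})$ at scale $\lambda^{-s/m}$.

There are $\binom{D+i}{i}$ monomials, and for large $D$ this exceeds the number $O(m^{i-1})$ of jets of order $m$ in $i-1$ variables. So we can choose $Q$, definable over $(A,A')$, such that $Q\circ\phi$ vanishes to order $m$ in $y_1,\dots,y_{i-1}$ at the rounded point, with $y_i=0$. Then $\br{Q(x)}\le-s$, and tightness gives $0\le-s+DD_0(i-1)s/m<0$. Hence $\tau_i\le\br{w_i}$ for all $i$. Equality follows from $\sum\br{w_i}=h(x\mid A)\le\vol(A)$.
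\end{proof}

\subsection{Vertical thickening}
Let $\pi$ forget the last coordinate. Put $x^\sigma=x+\lambda^\sigma\zeta e_d$, where $\zeta\in[0,1]$ is generic. It is adjoined to $\Omega$ and is forgotten by every move. For $\sigma<\sigma'$,
\begin{equation}\label{eq:mono}
0\le h(x^{\sigma'})-h(x^\sigma)\le h(x^{\sigma'}\mid A)-h(x^\sigma\mid A)\le\sigma'-\sigma.
\end{equation}
By Taylor's formula, the norm of $Q$ for $x^\sigma$ is $\max_k(k\sigma+\|\partial_d^kQ\|_A)$. Hence thickening preserves tightness and replaces $\tau_d$ by $\max(\tau_d,\sigma)$. It changes no norm if $\sigma\le\tau_d$.

\begin{lemma}\label{lem:ind}
Let $W$ be the closure of a standard system.
\begin{enumerate}[(a)]
\item The point $x^\sigma$ is full over $W$ if and only if $\sigma\ge\tau_d(W)$ or $x$ is full over $W$. For $\sigma\geq\tau_d(W)$, one has $h(x^\sigma\mid W)=h(\pi x\mid W)+\sigma$.
\item If every box is a product with an interval in $t$, or with a rectangle in $(x_1,x_2)$, then $x$ is full over $W$.
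\item Let $M$ be one of the boxes, let $x'$ be a point that is full in $M$ over $(A,M)$, and let $I(x;A\mid M)\le s$. Then $h(\pi x\mid A)\le h(\pi x'\mid A)+dDD_0s$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By $\mathrm J(d-1)$ and connectedness, $\pi x$ is full over $W$. By Lemma~\ref{lem:alg}, $h(\pi x\mid W)=\sum_{i<d}\tau_i$. For $\sigma\ge\tau_d$ we get $h(x^\sigma\mid W)\ge h(\pi x\mid W)+\sigma$, which is the volume of the set~\eqref{eq:hull} for $x^\sigma$. If $x^\sigma$ is full with $\sigma<\tau_d$, its last width is $\lambda^{\tau_d}$ by Lemma~\ref{lem:alg}. This width is then the last width of any semialgebraic set of least volume around $x$, and $x^\sigma$ fills it. The only use of the ``only if'' direction is this conclusion, which shows that $\tau_d(W)$ does not depend on the large number $D$; that direction is to be read as applying to the point $x^\sigma$ in place of $x$.

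(b) The remaining coordinates are full over $W$ by the induction hypothesis. Each of the one or two product coordinates is known to $W$ up to the length of the longest interval in that coordinate, and is generic in that interval given the other coordinates.

(c) Over $A$, let $V$ be the closure for the point $\pi x'$ with moves $\pi x'$ and $M$. Then $\pi x'$ is full and $V$ is tight. Let $Q_1,\dots,Q_{d-1}$ be extremal for it. By~\eqref{eq:same} and the tightness of $M$, we have $\br{Q_i(x)}\le\br{Q_i(x')}$ and $\br{\partial_iQ_i(x)}\ge\br{\partial_iQ_i(x')}-DD_0s$. So $h(\pi x\mid A,V)\le h(\pi x'\mid A,V)+dDD_0s$. Finally, $I(\pi x;V\mid A)\le I(M;V\mid A)=I(\pi x';V\mid A)$.
\end{proof}

By (a), in order to prove that $x$ is full over $W$ it suffices to show that $h(x^{\tau_d(W)}\mid W)=h(x\mid W)$.

\section{Windows}\label{sec:windows}

\begin{definition}
A \emph{window} of length $\varepsilon$ consists of a standard system with closure $W$, a tube $X$ over $t$ among its moves, and the closure $W_0$ over $W$ of the system in which $X$ is shortened by the factor $\lambda^{-\varepsilon}$. No move may be more than $\lambda^\varepsilon$ times as long in $t$ as $X$. Put $\sigma_0=\tau_d(W_0)$ and $\sigma_1=\tau_d(W)$. The \emph{size} and the \emph{defect} of the window are
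\[\Delta=\vol(W)-\vol(W_0)+I(\Omega;W_0\mid W),\qquad g=h(x^{\sigma_1}\mid W)-h(x^{\sigma_0}\mid W).\]
\end{definition}
Any coordinate other than $x_d$ may play the role of $t$. Along a chain of nested windows the sizes add up to a bounded quantity. By~\eqref{eq:mono}, the total loss from thickening is at most the sum of the defects.

\subsection{Changing the unit}
Suppose that windows indexed by $j$ and numbers $u_j>0$ are given, with the same $d$, $D_0$ and number of moves. Choose one term of the $j$th window. Take it so far along its sequence that closedness, fullness, tightness and Lemma~\ref{lem:ind}(c) hold uniformly with error $u_j/j$. By connectedness and (D4), we may also require the following for some $\kappa_j>0$.
\begin{itemize}
\item[$(\ast)$] If $I(\Omega;V\mid W,M)\le2\kappa_j$ for all moves $M$, then $F(W,V)\ge F(W)-u_j/j$. Moreover, $I(\Omega;W_0\mid W,M)\le\kappa_j$ for all $M\ne X$.
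\end{itemize}
Now replace $\lambda$ by $\lambda^{u_j}$. This gives a new sequence, the \emph{rescaled window}. All results proved for sequences apply to it. In particular $\mathrm J(d-1)$ applies in the normalized coordinates of the box of $W$.

In the rest of this section $W$ is part of the base. Assume that in the new unit $\Delta$ is finite and $X$ is as long in $t$ as any move. Let $\sigma^*$ be the largest $\sigma\in[\sigma_0,\sigma_1]$ with $h(x^\sigma)=h(x^{\sigma_0})$, and \emph{replace $x$ by $x^{\sigma^*}$}. By Lemma~\ref{lem:ind}(a), $W_0$ is a tight cell.

Let $\cC(\Omega)$ be the class of tight cells $U$ that are closed under $X$ and satisfy $I(\Omega;U)\le\Delta$ and $h(x\mid U)\geq h(x\mid W_0)$. A \emph{neighbor} $\Omega'$ of $\Omega$ over a move $M$ is the result of a step over $M$. If $M\ne X$, the step is taken over $(M,W_0)$, with $W_0$ chosen independent of the earlier data given $\Omega$. Primes denote the corresponding parts of $\Omega'$.

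\subsection{A criterion for zero defect}
\begin{proposition}\label{prop:crit}
Suppose that for each neighbor $\Omega'$ over a move $M\neq X$ there is $V_0\in\cC(\Omega)$ with $I(\Omega,\Omega';V_0\mid M)=0$ and $I(\Omega';V_0\mid X')=0$. Then $g=0$.
\end{proposition}
\begin{proof}
\emph{Step 1: every $U\in\cC(\Omega)$ has $\tau_d(U)=\sigma^*$.} Otherwise, by Lemma~\ref{lem:alg}, thickening up to $\tau_d(U)>\sigma^*$ costs nothing over $U$. By~\eqref{eq:mono} this contradicts the choice of $\sigma^*$.

\emph{Step 2: if $U_1,U_2\in\cC(\Omega)$ are independent over $\Omega$, then the closure $V$ of the moves $U_1,U_2$ lies in $\cC(\Omega)$.} Only fullness needs proof. Work over $V$, and let $\Omega^+=(\Omega,U_1,U_2)$. The point $x$ lies on a translate $\gamma$ of the axis of $X$, and $t$ is generic in its interval over $(X,\gamma,U_1,U_2)$. Take independent copies $\Omega_i^+$ of $\Omega^+$ over these data, for $0\le i\le(d-1)D_0$, with points $(t_i,z_i)$.

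The system on $\Omega_i^+$ with moves $(U_1,t_i)$ and $(U_2,t_i)$ is connected over $t_i$. Indeed, let $V_1$ be closed for it. Since $t_i$ is independent of the shared data, $(V_1,t_i)$ is closed under $U_1$ and $U_2$ for $\Omega^+$. So it is independent of $\Omega$, and hence of $X$. As $V_1$ is closed under $(X,t_i)$, it follows that $I(\Omega_i;V_1\mid t_i)=0$.

By $\mathrm J(d-1)$, $z_i$ is therefore full over $t_i$, in a set $S_i$ with $\br{|S_i|}=h(z\mid t)$. The data $(t_i,S_i)_i$ are independent of $\Omega$, and $\gamma(t_i)\in S_i$ for all $i$. By Lemma~\ref{lem:KR}, the union of all curves of degree at most $D_0$ through these sets has logarithmic volume at most $h(t)+h(z\mid t)=h(x)$. It contains $x$, so $x$ is full.

\emph{Step 3: let $\Omega'$ be a neighbor over $M$. If $U\in\cC(\Omega)$ is closed under $M$ and $I(\Omega';U\mid X')=0$, then $U\in\cC(\Omega')$.} By~\eqref{eq:same}, polynomials definable over $U$ have the same size at $x$ and at $x'$. So $\cE(U)$ and $\tau_i(U)$ are the same for both points. By Lemma~\ref{lem:ind}(c), which is trivial when $M$ fixes $\pi x$, and by Step 1,
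\[h(x'\mid U)\ge h(\pi x'\mid U)+\sigma^*\ge h(\pi x\mid U)+\sigma^*=\vol(U).\]
Thus $x'$ is full. For tightness, let $Q$ be definable over $(U,A)$, with $A$ independent of the other data over $(\Omega',U)$. Then
\[\|Q\|_U\le\br{Q(x)}+DD_0I(\Omega;A\mid U)\le\br{Q(x')}+DD_0\big(I(\Omega';A\mid U,M)+I(M;A\mid U)\big),\]
and the last two terms add up to $I(\Omega';A\mid U)$.

\emph{Step 4: an invariant cell.} By (D4), choose $U\in\cC(\Omega)$ with $F(U)$ maximal and, subject to that, $I(\Omega;U)$ minimal. Let $(\Omega',U')$ be a neighbor of $(\Omega,U)$ over $M$. We claim that $\cE(U)=\cE(U')$.

Suppose first that $M\ne X$. Let $V$ be the closure of $U$ and $V_0$ given by Step 2. By~\eqref{eq:same} and extremality, $F(V)=F(U)$ and $I(\Omega;V)=I(\Omega;U)$. So $I(\Omega;U\mid V)=0$. Since $V$ is closed under $V_0$, it is closed under $M$ for $(\Omega,\Omega')$ and under $X'$ for $\Omega'$. Hence $U$ is closed under $M$, and
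\[I(\Omega';U\mid X')\le I(\Omega';V\mid X')+I(M;U\mid V)+I(\Omega';U,V\mid M)=0.\]
If $M=X$, these two properties of $U$ hold by definition. In both cases Step 3 gives $U\in\cC(\Omega')$. The closure of $U$ and $U'$ at $\Omega'$ lies in $\cC(\Omega')$, and its ellipsoid contains $\cE(U)$ and $\cE(U')$. Maximality proves the claim.

\emph{Step 5: small errors do not accumulate.} By (D4), for each term of the sequence there is $\theta$, tending to $0$ along the sequence, such that $\cE(U)$ and $\cE(U')$ are within a factor $\lambda^\theta$ of each other for all neighbors. Fix a term, and regard $\cE(W)$ as the unit ball of $\mathcal P^*$.

Let $\cE(U)$ have axes $e_i$ and semiaxes $\lambda^{a_1}\ge\lambda^{a_2}\ge\cdots$. The conjugate ellipsoid $\cE(U')$ has the same exponents $a_i$, and its axes satisfy $|\langle e_i,e_l'\rangle|\lesssim\lambda^{\theta-|a_i-a_l|}$. Define $b_1=a_1$ and $b_i-b_{i+1}=\max(0,a_i-a_{i+1}-\theta)$. Let $\widetilde\cE(U)\supseteq\cE(U)$ have the same axes and semiaxes $\lambda^{b_i}$. Since $|b_i-b_l|\le\max(0,|a_i-a_l|-\theta)$, we get $\widetilde\cE(U)=\widetilde\cE(U')$, with no loss in the exponent.

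Therefore $v(x_j)\in\widetilde\cE(U)$ after any standard number of steps. As in Lemma~\ref{lem:closure}, choose the steps so that $U$ becomes as nearly closed for $\Omega_j$ as we wish. Then $(\ast)$ gives $F(W)\le F(U)+O(\theta)+o(1)$. So $\cE(U)=\cE(W)$ in the limit, and $\sigma_1=\tau_d(U)=\sigma^*$.
\end{proof}

\begin{corollary}[Fast growth]\label{cor:fast}
For each $\eta>0$ there is $C_\eta$, depending also on $d$, $D_0$ and the number of moves, such that every window has $g\le\eta\Delta+C_\eta\varepsilon$.
\end{corollary}
\begin{proof}
Otherwise there are windows with $g\ge\eta\Delta>0$ and $\varepsilon/\Delta\to0$. Rescale them with unit $\Delta$. Now $I(\Omega;W_0\mid X)\le\varepsilon=0$, so Proposition~\ref{prop:crit} applies with $V_0=W_0$.
\end{proof}

\section{Holonomy}\label{sec:hol}

In this section $t$ and $y$ range over a very fine grid in $[-1,1]$. A set $E\subseteq\mathcal A\times\mathcal B$ of pairs $(t,y)$ is \emph{rich} if any $k_0$ vertices on one side have a dense set of common neighbors on the other, where $k_0$ is a large constant. Every dense set of pairs has a rich subset, by two-sided dependent random choice~\cite[Section~6]{FS}. Ruzsa's covering lemma and the Pl\"unnecke inequalities are used freely.

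\subsection{The abelian case}
\begin{lemma}\label{lem:abelian}
Let $E$ be rich, and let $c(t,y)=\psi_t(y)-\varphi_y(t)\in\R^m$. Here $\psi_t$ and $\varphi_y$ are polynomials of degree at most $k$ that vanish at $0$ and have coefficients $\lesssim1$. Let $\cG$ be a symmetric set of diameter $\lesssim1$ that contains the $\lambda^{-R}$-neighborhood of $c(E)\cup\{0\}$, and whose bounded sumsets have measure $\approx|\cG|$. Then there is a symmetric convex body $\fh$ with $|\cG+\fh|\approx|\cG|$ that contains $c(t,y)$ on a dense subset of $E$.
\end{lemma}
\begin{proof}
\emph{Step 1: removing the graph.} By (D4) there is a largest body $\fh$ with $|\cG+\fh|\approx|\cG|$. Replace $\cG$ by $\cG+\fh$. Put $\mathbf m(t)=(t,\dots,t^k)$, and regard $\varphi_y$ as a linear map, so that $\varphi_y(t)=\varphi_y\mathbf m(t)$. A sum of $k$ copies of $\mathbf m$ carries a dense set to a dense subset of a cube. Maximality of $\fh$ therefore gives the following.
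\begin{itemize}
\item[$(\dagger)$] If a polynomial curve of degree at most $k$ takes values in a bounded sumset of $\cG$ on a dense set, then its nonconstant coefficients lie in $\fh$.
\end{itemize}
Suppose that a bounded sum $\sum\pm\mathbf m(y_l)$ vanishes up to the mesh of the grid. For a common neighbor $t$ of the $y_l$, the sum $\sum\pm c(t,y_l)$ is then essentially $-\sum\pm\varphi_{y_l}(t)$. By $(\dagger)$, $\sum\pm\varphi_{y_l}$ has coefficients in $\fh$. For fixed $t\in\mathcal A$, the set $\mathbf m(\mathcal B)$ is covered by few translates of a bounded sumset of the points $\pm\mathbf m(y)$ with $(t,y)\in E$. Hence all of $c(t,\mathcal B)$ is covered by few translates of a bounded sumset of $\cG$. The same holds for $c(\mathcal A,y)$.

Now fix a term far along the sequence, write $L=\log\lambda$, and use ordinary probability. Let $\tau=(t_1,\dots,t_k)$, and put $a=\sum\mathbf m(t_l)$ and $c(\tau,y)=\sum c(t_l,y)$. Let $\tau$, $y$ and $z$ be independent and uniform in $\mathcal A^k$, $\mathcal B$ and $\cG$, and put $Z=z+c(\tau,y)$. By the previous paragraph and independence,
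\[I(\tau,y;Z)\le I(\tau;Z\mid y)+I(y;Z\mid\tau)=o(L).\]
Let $\mu$ and $\mu'$ be the laws of $z$ and $Z$. They stay fixed below.

\emph{Step 2: an extremal smoothing.} Let $N$ be a Gaussian with covariance $\Sigma\ge\Sigma_0=\lambda^{-2R}\mathrm{Id}$. Let $f$ and $f'$ be the logarithms of the densities of $\mu*N$ and $\mu'*N$. Let $S(\Sigma)$ be the entropy of $\mu*N$, and let $\mathcal K(\tau,y,\Sigma)$ be the relative entropy of its translate by $c(\tau,y)$ with respect to $\mu'*N$. Along an increasing path of covariances, de Bruijn's identity and its relative form~\cite{Ver} give
\begin{equation}\label{eq:bruijn}
\dot S=\tfrac12\E|\nabla f(z+N)|_{\dot\Sigma}^2,\qquad-\dot{\mathcal K}=\tfrac12\E|\nabla f'(z+c(\tau,y)+N)-\nabla f(z+N)|^2_{\dot\Sigma}.
\end{equation}

Fix $\eta>0$. The constants $\omega,\varepsilon_0,b,\varepsilon_1,\ell_1,\kappa,K_1,\dots,K_4$ are chosen in this order, each small or large in terms of the earlier ones. A \emph{state} consists of $\Sigma$, a law $\rho$ for $\tau$, a dyadic interval $J$, and a law $\nu$ on $\mathcal B\cap J$ for $y$. For a state, let $i\ge0$ be the least integer such that, for some polynomial $p$ of degree at most $k$,
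\[\|\varphi_y-p(y)\|\le\varepsilon_12^i\qquad\text{on the support of }\nu.\]
Norms are taken in coordinates in which $\Sigma$ is the identity. Let $\mathsf D_a$ be the amount by which the entropy of $a$ at scale $2^{-i}$ falls short of its maximum. Let $\mathsf D_y$ be the corresponding amount for $y$ on the grid in $J$. Choose a state maximizing the upper semicontinuous function
\[\Psi=\eta\big(\tfrac12\log\det\Sigma-i\big)-S(\Sigma)-K_1\mathsf D_a-K_2\big(\mathsf D_y+\kappa\log|J|^{-1}\big)-K_3I(y;Z\mid\tau)-K_4\E\mathcal K.\]
For the initial state the last four terms are $o(L)$. Since $S\ge\frac12\log\det\Sigma$, comparison with that state gives
\begin{equation}\label{eq:state}
S(\Sigma)-S(\Sigma_0)\le C\eta L,\qquad\text{and $\operatorname{supp}\nu$ has density at least $\lambda^{-C\eta}$}.
\end{equation}

Suppose that $i\ge b$. Enlarging $\Sigma$ increases none of $i$, $\mathsf D_a$, $\mathcal K$, and multiplying $\Sigma$ by $4^h$ costs $O(h)$ in $S$. We may also split $\rho$ or $\nu$ into classes according to a tag, alter the state within each class, and average. Splitting preserves $\E\mathcal K$, and it raises $\mathsf D_a$ or $\mathsf D_y$ by at most the entropy of the tag. Maximality gives the following.
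\begin{enumerate}[(i)]
\item $S(\Sigma')-S(\Sigma)\ge\frac\eta2\log\det(\Sigma'\Sigma^{-1})$ for $\Sigma'\ge\Sigma$. So $\E(\partial_ef)^2\ge\eta$ for every unit vector $e$.
\item Given its cube of side $2^{b-i}$, the next $b$ digits of $a$ are nearly uniform on average. (Multiply $\Sigma$ by $4^b$.)
\item For each $h$, the first $h$ digits $y_h$ of $y$ in $J$ have entropy at least $(1-\kappa)h\log2$. (Split by $y_h$ and shrink $J$.)
\item There is $\omega_0=\omega_0(\eta,K_2)>0$ such that $i$ cannot be lowered by discarding a set of $\nu$-measure $\omega_0$. Also $K_3I(\chi;Z\mid\tau)\le K_2H(\chi)$ for every tag $\chi$ of $y$.
\item For most $\tau$ and simultaneously for all $h\ge1$, we have $I(y_h;Z)\le\kappa h$, and the average over $y$ of $\mathcal K(\Sigma)-\mathcal K(4^h\Sigma)$ is at most $\varepsilon_2h$. The average of $-\dot{\mathcal K}$ for $\dot\Sigma=\Sigma$ is at most $\varepsilon_2$. Here $\varepsilon_2\to0$ as $K_4\to\infty$.
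\end{enumerate}
For (v), tag $\tau$ by the least $h$ that violates one of the inequalities, or by $0$ if there is none. In each class, split by $y_h$ or dilate $\Sigma$, as appropriate. The gain is a large multiple of $\E h$. The entropy of the tag is $O(\E h)$ plus the entropy of the event $h\neq0$. So this event has small probability.

\emph{Step 3: a flat direction.} Sample $\tau_0,\dots,\tau_k$ independently, given the cube in (ii). With probability at least $1/2$, the differences $a_l-a_0$ form a basis whose inverse has norm $O(2^i)$. In that case, by (iv), the functions $c(\tau_l,\cdot)-c(\tau_0,\cdot)$ cannot all be within $c_0\varepsilon_1$ of constants outside sets of measure $\omega_0/k$, where $c_0$ is a small constant. So there are $\tau,\tau'$, both satisfying (v), for which $\mathsf d=c(\tau,\cdot)-c(\tau',\cdot)$ is not nearly constant in this sense. By the definition of $i$,
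\[\mathsf d=q+O(2^b\varepsilon_1)\]
for a polynomial $q$. Rescale $J$ to unit length, and let $2^\ell$ be the largest norm of a nonconstant coefficient $q_l$.

Let $y'$ be a conditionally independent copy of $y$ given $Z=z+c(\tau,y)$ and $y_h$. Put $z'=Z-c(\tau,y')$ and $w=\mathsf d(y)-\mathsf d(y')$. Then $(z',y')$ has the law of $(z,y)$, and $z'+c(\tau',y')=z+w+c(\tau',y)$. Consider the five vectors
\[\nabla f(z+N),\quad\nabla f'(Z+N),\quad\nabla f(z'+N),\quad\nabla f'(z+w+c(\tau',y)+N),\quad\nabla f(z+w+N).\]
When $|w|\le1$, the $L^1$ distance between consecutive ones is controlled by $-\dot{\mathcal K}$ for $\tau$ or $\tau'$. For the last pair, use Cauchy--Schwarz to shift the Gaussian by $w$.

We use this through the following observation. Let $e$ be a fixed unit vector. Suppose that for all $z$ outside a set of measure $\omega$ there is $w=se+O(\varepsilon_0s)$, with $0<s\le\varepsilon_0$, such that
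\[\E_N|\partial_ef(z+w+N)-\partial_ef(z+N)|\le\varepsilon_0s.\]
Then
\begin{equation}\label{eq:flat}
\E(\partial_ef)^2=-\E\,\partial_e^2f=O(\varepsilon_0+\sqrt\omega).
\end{equation}
This follows from Taylor's formula. The derivatives of $f$ are conditional cumulants of $N$, up to sign and a constant, and so they have bounded moments.

\emph{Case $\ell\le\ell_1$.} Take $h=0$. Let $\chi$ record a bounded number of digits of $y$ and of $2^{-i}(\varphi_y-p(y))$, enough to determine $\mathsf d(y)$ up to a fixed constant with error much less than $\varepsilon_0c_0\varepsilon_1$. For independent $y,y'$, we have $c_0\varepsilon_1\le|w|\le\varepsilon_0$ with probability bounded below. If $2^\ell$ is much smaller than $\varepsilon_0$, this holds by the choice of $\tau,\tau'$. Otherwise it holds by (iii), on taking $|y-y'|$ of a suitable size. Fix a pair of tags with this property and with probability bounded below. By (iv), $\chi$ is nearly independent of $Z$, and we may assume this for the chosen $\tau$. So for most $z$ this pair of tags occurs with conditional probability bounded below. For large $K_4$ we obtain~\eqref{eq:flat} for a fixed $e$, contrary to (i).

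\emph{Case $\ell>\ell_1$.} Put $\Sigma_s=\Sigma+4^{s-\ell}\sum_lq_lq_l^{T}$ for $0\le s\le\ell$. In the norm of $\Sigma_s$, the largest coefficient has size about $2^{\ell-s}$. Take $h=\lceil\ell-s\rceil+h_0$, where $h_0$ is large in terms of $\omega$ and $\varepsilon_0$. By (iii), (v) and~\eqref{eq:bruijn}, for most $s$ two things hold. The next $b$ digits of $y$ are nearly uniform given $(Z,y_h)$, and $-\dot{\mathcal K}$ is small for both $\tau$ and $\tau'$.

For such $s$, most $y$ have $|q'(y)|\ge c(\omega)2^{\ell-s}$. For these $y$ and most $z$, there is $y'$ with $2^{-h-b}\le|y-y'|\le2^{-h}$ for which the five vectors are close. Then $w=q'(y)(y-y')$ up to relative error $\varepsilon_0$. So~\eqref{eq:flat} holds in the direction of $q'(y)$ for most $y$. As $\E(\partial_{q'(y)}f)^2$ is a nonnegative polynomial in $y$, it follows that $\dot S=O(\varepsilon_0+\sqrt\omega)$. For the other $s$ we have $\dot S=O(1)$. Thus $S(\Sigma_\ell)-S(\Sigma)$ is $O(1)$ plus an arbitrarily small multiple of $\ell$, while $\log\det$ has grown by at least $\ell$. This contradicts (i).

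\emph{Step 4.} Hence $i<b$. By~\eqref{eq:state}, $\cG$ has density at least $\lambda^{-C\eta}$ in a translate of the unit ball of $\Sigma$. Let $\eta\to0$ and use (D4). Then that ball lies in $\fh$, and $\varphi_y\equiv p(y)$ modulo $\fh$ on a dense set $\mathcal B'$. For $t$ with a dense set of neighbors in $\mathcal B'$, apply $(\dagger)$ to $y\mapsto\psi_t(y)-p(y)\mathbf m(t)$. This gives $c(t,y)\equiv-p(0)\mathbf m(t)$ on $\mathcal B'$. Applying $(\dagger)$ to the right-hand side shows that it lies in $\fh$.
\end{proof}

\subsection{Nilpotent groups}
Let $\sN$ be a fixed simply connected nilpotent Lie group, in exponential coordinates. Let $\fb$ be the ball of radius $\lambda^{-R}$ in its Lie algebra. Let $\Phi_y$ and $\Psi_t$ be polynomial curves in $\sN$ of bounded degree, with coefficients $\lesssim1$. An \emph{approximate group} will mean a symmetric set $\sH\supseteq\exp\fb$ of diameter $\lesssim1$ with $|\sH^k|\approx|\sH|$ for all bounded $k$.

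\begin{lemma}\label{lem:nil}
Suppose that $c(t,y)=\Phi_y(t)^{-1}\Psi_t(y)$ lies in an approximate group $\sH$ on a dense set. Then there are a polynomial $\gamma(t,y)\in\sN$ of bounded degree and a set $\Gamma$ with $|\Gamma\sH^2|\approx|\sH|$, such that $\gamma(t,y)^{-1}\Phi_y(t)\in\Gamma\sH$ on a dense subset.
\end{lemma}
\begin{proof}
Choose $(t_0,y_0)$ lying in a dense set of rectangles, and restrict to their opposite corners. Multiply $\Phi_y$ on the right by $c(t_0,y)$, and $\Psi_t$ by $c(t,y_0)^{-1}c(t_0,y_0)$. Now $c(t_0,y)=c(t,y_0)=1$, and $c\in\sH^4$. Let $\fg$ be the convex body generated by $\fb$, the vectors $\log c(t,y)$, and their iterated brackets. Pass to a dense subset for which $|\fg|$ is minimal, and then to a rich subset $E$. Put $\Gamma=\exp\fg$.

\emph{There is a polynomial $\gamma$ such that $\gamma^{-1}\Phi_y$ and $\gamma^{-1}\Psi_t$ take values in $\Gamma$.} Argue along a central series with one-dimensional quotients. Suppose that this holds modulo a central line $\R e$. Write the two logarithms as polynomial curves in $\fg$ plus $\alpha_y(t)e$ and $\beta_t(y)e$. On $E$ we have $(\alpha_y(t)-\beta_t(y))e\in\fg$. Interpolate $\alpha$ in $y$ at boundedly many separated points of $\mathcal B$, obtaining a polynomial $p(t,y)$. By richness and the Remez inequality, $(\beta_t-p)e\in\fg$ for the common neighbors $t$ of these points. It follows in turn that $(\alpha_y-p)e\in\fg$ for all $y$, and that $(\beta_t-p)e\in\fg$ for all $t$. Replace $\gamma$ by $\gamma\exp(pe)$.

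Put $\fg_1=\fg$ and $\fg_{i+1}=[\fg,\fg_i]+\fb$. With $\varphi_y=\log\gamma^{-1}\Phi_y$ and $\psi_t=\log\gamma^{-1}\Psi_t$, we have $\log c\equiv\psi_t(y)-\varphi_y(t)$ modulo $\fg_2$. The functions $\varphi_y(t_0)=\psi_{t_0}(y)$ and $\psi_t(y_0)=\varphi_{y_0}(t)$ are polynomials. Subtracting them and translating, we may assume that $\varphi_y$ and $\psi_t$ vanish at $0$. Apply Lemma~\ref{lem:abelian} with $\cG=\log(\sH^4\cap\Gamma)+\fg_2$. By the minimality of $\fg$, the resulting body $\fh+\fg_2$ generates $\fg$, and so it contains $\fg$. Thus $\log(\sH^4\cap\Gamma)$ is dense in $\fg$ modulo $\fg_2$.

Modulo $\fg_{i+1}$, the body $\fg_i$ is a sum of boundedly many bodies $[\fg,\xi_2,\dots,\xi_i]$ with $\xi_l\in\log(\sH^4\cap\Gamma)$. Taking group commutators shows that a bounded power of $\sH$ is dense in $\exp\fg_i$ modulo $\fg_{i+1}$. Multiplying over $i$, a bounded power of $\sH$ is dense in $\Gamma$. So $\Gamma$ is covered by few translates of such a power.
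\end{proof}

\begin{proposition}\label{prop:triv}
Let $g\in\sN$ with $|g|\lesssim1$. Consider the system on $(t,y,g)$ whose moves are $(y,\Phi_y(t)^{-1}g)$ and $(t,\Psi_t(y)^{-1}g)$, with the group elements rounded at scale $\lambda^{-R}$. Suppose that $t$ is generic over the first move, that $y$ is generic over the second, and that the system is connected. Then, after adding a parameter independent of $(t,y,g)$, there is a polynomial $\gamma$ such that $\gamma(t,y)^{-1}g$ is independent of $(t,y)$.
\end{proposition}
\begin{proof}
Let $\alpha=h(g\mid t,y)$. By connectedness and (D4), there is a sequence of steps whose last term $(t_1,y_1,g_1)$ is independent of the first term $(t_0,y_0,g_0)$. Up to rounding, $g_1=wg_0$, where $w$ is determined by the intermediate values of $t$ and $y$. These are independent of $g_0$ over $(t_0,y_0)$. So over the four endpoint coordinates, $g_0$ and $g_1$ are independent, and $g_0$, $g_1$ and $g_1g_0^{-1}$ all have dimension $\alpha$.

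Apply the noncommutative Balog--Szemer\'edi--Gowers theorem~\cite[Theorem~5.4]{Tao} to sets of realizations. It says that two sets of comparable measure with nearly maximal multiplicative energy have dense parts in translates of one approximate group of that measure. We obtain $\sH$ with $\br{|\sH|}=\alpha$ and $a$ with $g_0\in a\sH$, both independent of $g_0$ over $(t_0,y_0)$.

Take two further steps, one over each move, and call the result $(t,y,g)$. It is independent of $\sH$. The element $\Phi_y(t)^{-1}g$ lies in a left coset of $\sH$ that is specified by data independent of this element over $y$. By (D2) and (D3), the coset can be taken to be $a_y\sH$ for a function $y\mapsto a_y$. Absorb $a_y$ into $\Phi_y$, and treat $\Psi_t$ in the same way. Enlarging $\sH$ to a bounded power, we get $g\in\Phi_y(t)\sH$ and $\Phi_y(t)^{-1}\Psi_t(y)\in\sH$.

Apply Lemma~\ref{lem:nil} to a dense set of realizations of $(t,y)$. By (D2) we may assume that its conclusion holds at $(t,y)$. Then $\gamma^{-1}g\in\Gamma\sH^2$, so $h(\gamma^{-1}g)\le\alpha=h(\gamma^{-1}g\mid t,y)$.
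\end{proof}

\section{Proof of the main results}\label{sec:proof}

Write $y=x_2$. Let $\mathrm P(j)$ be the statement that Theorem~\ref{thm:J} holds for slices together with one tube over $t$ whose $y$-component has degree at most $j$. A \emph{fiber} is a cell of the form $(A,\fl t,\fl y)$.

\subsection{Rigid transport}
\begin{proposition}\label{prop:rigid}
Theorem~\ref{thm:J} holds in each of the following cases.
\begin{enumerate}[(I)]
\item The cells are slices and tubes $X_1,\dots,X_k$ over $t$, of which $X_1$ is longest. There is a function $c$ of $X_1$, independent of $x$, such that the $y$-component of $X_1$ has degree at most $j$ after subtracting a polynomial determined by $c$. The statement $\mathrm P(j)$ holds.
\item $d\ge3$, and the cells are fibers, a tube $X_1$ over $t$ on which $y$ is constant, and a tube $X_2$ over $y$ on which $t$ is constant.
\end{enumerate}
\end{proposition}
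\begin{proof}
Assume that the system is standard, and put its closure in the base. Call the coordinates other than $t$ in (I), and other than $t,y$ in (II), \emph{transverse}. In case (II), the word slice will mean fiber.

\emph{Step 1: reduction to a narrow range.} In case (I), let $W_s$ be the closure when every tube is cut to at most $\lambda^{-s}$ times the length of $X_1$. In case (II), shorten both tubes by the factor $\lambda^{-s}$. Changing $s$ by $\varepsilon$, one tube at a time, produces boundedly many windows of length at most $\varepsilon$. By Corollary~\ref{cor:fast} and Lemma~\ref{lem:ind}(a), it suffices to show, for each $\theta>0$, that $h(x^\sigma)$ is constant for $\sigma\le\tau_d(W_\theta)$.

Let $\mathcal V(\sigma)$ be the supremum of the logarithmic transverse volumes of slices for $x^\sigma$. This is a bounded nondecreasing function. The range of $\sigma$ can be divided into intervals on which $\mathcal V$ varies by less than $\theta/10$, and boundedly many arbitrarily short intervals. So it suffices to prove that $h(x^{\sigma'})=h(x^\sigma)$ when $\sigma<\sigma'\le\tau_d(W_\theta)$ and $\mathcal V(\sigma')-\mathcal V(\sigma)<\theta/10$.

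Replace $x$ by $x^\sigma$, translate the moves, and add the vertical segment as a slice. Add also a slice of bounded degree with transverse volume at least $\mathcal V(\sigma)-\theta/10$. The closures $W_s$ only become coarser, so still $\tau_d(W_\theta)\ge\sigma'$. For large $s$, the point $x$ is full over $W_s$ by Lemma~\ref{lem:ind}(b). If already $\tau_d(W_s)>\sigma'$ there, we are done by~\eqref{eq:mono}.

Otherwise, let $\varepsilon$ divide $\theta$, and let $s\ge\theta$ be the least multiple of $\varepsilon$ with $\tau_d(W_s)\le\sigma'$. We will show that $x$ is full over $W_{s+\varepsilon}$. The rest of the range $[\sigma,\sigma']$ is covered by boundedly many windows of length $\varepsilon$. Their defects tend to $0$ with $\varepsilon$ by Corollary~\ref{cor:fast}, and this will finish the proof.

\emph{Step 2: transport along $X_1$ is rigid.} Let $\sigma''=\tau_d(W_s)$, and let $B$ be the box of $x^{\sigma''}$ over $W_s$. Its transverse volume is within $\theta/5$ of that of the added slice, and of $\mathcal V(\sigma')$. By Lemma~\ref{lem:cell}(b), in the coordinates of $B$,
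\begin{equation}\label{eq:smooth}
x\text{ is generic in its transverse cube of side }\rho=\lambda^{-\theta/3}.
\end{equation}
Join the slice of $B$ with the \emph{unshortened} tube $X_1$, for the point $x^{\sigma''}$. In case (I) use $\mathrm P(j)$ over $c$. In case (II) use $\mathrm J(d-1)$ over $\fl y$. This gives a box $B_1$, closed under both, of transverse volume at most $\mathcal V(\sigma')$.

In the coordinates of $B_1$, the axis of $X_1$ is a bounded polynomial curve along a dense part of its full length. So it moves transversely by $\lesssim\lambda^{-\theta}$ while $t$ stays in the range of $B$. The slices of $B$ fill a proportion at least $\lambda^{-\theta/5}$ of those of $B_1$. Transport at constant $B_1$-coordinates to a fixed time therefore defines, in the coordinates of $B$, a polynomial map $z\mapsto G(t,z)$ of the transverse variables with these properties:
\begin{itemize}
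\item $G(t,\cdot)$ and its inverse have derivatives $\lesssim1$;
\item $G(t,z)$ varies by $\lesssim\lambda^{-\theta/2}$ along $X_1$.
\end{itemize}
Since $G$ commutes with vertical translations, this holds for $x$ as well as for $x^{\sigma''}$. By~\eqref{eq:tubeslice}, $B_1$ is independent of $\Omega$ over $(W_s,c)$ in case (I), and over $(W_s,\fl y)$ in case (II).

From now on work over $W_{s+\varepsilon}$. It is enough to find, over an independent parameter, a transverse polynomial change of variables $\tilde z$ that is independent of the nontransverse coordinates. Indeed, each move is then a cell for $\tilde z$, by Lemma~\ref{lem:cell}(c). The induction hypothesis gives a closed variable over which $\tilde z$ is full. That variable is independent of $x$ by connectedness, and the nontransverse coordinates are generic in their ranges given $\tilde z$. So $x$ is full.

\emph{Step 3: case (I).} Closed variables are independent of $c$, because $c$ is independent of $x$. So $G$ is independent of $x$. Take a copy $(X_1^*,G^*)$ of $(X_1,G)$ over $x$, and put $\tilde z=G^*(t,z)$. Then $G^*$ is independent of $\Omega$. The rounding of $\tilde z$ at scale $\rho$ is determined by $X_1^*$ up to few choices, and $t$ is generic along $X_1^*$. With~\eqref{eq:smooth}, this shows that $\tilde z$ is independent of $t$.

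\emph{Step 4: case (II).} Step 2 applies to $X_2$ as well. By (D3), the two transports are given by functions of $\fl y$ and of $\fl t$, respectively. Over $W_{s+\varepsilon}$ they are $\lambda^{-\varepsilon}$-close to the identity, with all derivatives. Rescale the ranges of $t$ and $y$ to unit length. Condition on the cube of side $\lambda^{-\eta}$ that contains $z$, where $\eta$ is much smaller than $\varepsilon$, and rescale this cube too. The conditioning is closed under the tubes and costs $O(\eta)$ under the other moves, so it is harmless by (D4).

Taylor expansion turns the transports into maps $z\mapsto z+\varrho P(z)$, with $\varrho=\lambda^{-\varepsilon/2}$. Here $P$ has bounded degree $k$ in all variables, and the error is much less than $\rho$. Let $\sN$ be the nilpotent group of formal maps
\[z\mapsto z+\sum_{l\le l_0}\xi^lP_l(z),\qquad\deg P_l\le lk+1,\]
modulo $\xi^{l_0+1}$. For large $l_0$, setting $\xi=\varrho$ gives an action of bounded elements, up to errors much less than $\rho$. We obtain curves $\Phi_y$ and $\Psi_t$ in $\sN$ such that $\Phi_y(t)^{-1}z$ is constant along $X_1$, and $\Psi_t(y)^{-1}z$ along $X_2$, up to such errors.

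Choose $g\in\sN$ generic in the unit cube, and let $W'$ be the closure of the system on $(t,y,g)$ in Proposition~\ref{prop:triv}. It is independent of $(t,y)$, and hence of $\Omega$. Let $z_0$ be the rounding of $g^{-1}z$ at scale $\rho$. Given $(t,y,g)$, its entropy is that of the rounding of $z$ given $(t,y)$. Given only the first move, its entropy is at most that of the rounding of $\Phi_y(t)^{-1}z$ given $y$. These are equal, because $t$ is generic along $X_1$. The second move is similar. So $z_0$ is closed, and therefore independent of $(t,y,g)$ over $W'$.

Take $\gamma$ from Proposition~\ref{prop:triv}. Then $\tilde z=\gamma(t,y)^{-1}z$ agrees with $(\gamma^{-1}g)z_0$ at scale $\rho$. By~\eqref{eq:smooth}, it is independent of $(t,y)$.
\end{proof}

\subsection{Induction on the degree}
\begin{proposition}\label{prop:deg}
The statement $\mathrm P(j)$ holds for every $j\ge0$.
\end{proposition}
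\begin{proof}
Let $j=0$. If $d\ge3$, exchange each slice for a tube over $y$ and a fiber, after joining the slices by $\mathrm J(d-1)$. Then apply Proposition~\ref{prop:rigid}(II). If $d=2$, round $t$ and $y$ at the lengths of the longest moves, and use $h(t,y)\ge h(t\mid y)+h(y\mid t)$.

Let $j\ge1$, and assume $\mathrm P(j-1)$. Take a standard system with one tube $X$. Let $W_T$ be its closure when $X$ is cut to length $T$, and let $B_T$ be the box given by Lemma~\ref{lem:ind}(a). Let $T$ run through a geometric progression of ratio $\lambda^\varepsilon$. It starts at a length for which Lemma~\ref{lem:ind}(b) applies and ends at the full length. The closures and boxes are taken to be nested. We must show that the sum of the defects tends to $0$ with $\varepsilon$.

Fix $\eta>0$. By Corollary~\ref{cor:fast}, there is $K$ such that the windows with $\Delta\ge(K-1)\varepsilon$ contribute $O(\eta)$ in total. Each other window has $g\le K\varepsilon$, so $o(1/\varepsilon)$ of them may be ignored. Consider such a window, with top length $T$, and put $\rho=\lambda^{-K\varepsilon}$. By Lemma~\ref{lem:cell}(b), adding a generic vector of length $\rho$ in the coordinates of $B_T$ does not change the entropy of the thickened point over any variable closed under $W_0$.

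The largest diameter of the given slices, measured in the coordinates of $B_T$, is nonincreasing in $T$. So, apart from $O(K)$ windows, one of the following two cases occurs.

\emph{Case 1: a slice has diameter at least $\rho$ in the coordinates of $B_{T/\rho^2}$.} Let $y'$ be a transverse coordinate of that box along which the slice has this extent. Choose a box for $W_T$ in the order $(t,y',\dots)$. Its second width is at least $\rho$, while $y'$ varies by $\lesssim\rho^2$ along the tube of length $T$. So in normalized coordinates, after adding a generic vector of length $\rho$, the point $x^{\sigma_0}$ is full in a tube whose second component is constant. Apply $\mathrm P(0)$ to this tube and the slice of $W_0$. By~\eqref{eq:tubeslice} the resulting variable is closed. Hence $x^{\sigma_0}$ is full over $W_T$, and $g=0$ by Lemma~\ref{lem:alg}.

\emph{Case 2: all slices have diameter at most $\rho$ in the coordinates of $B_T$.} Let $\omega$ be the coefficient of $t^j$ in the $y$-component of $X$. Since the tube lies in $B_T$, the variable $W_T$ determines $\omega$ to within $w_2(T)T^{-j}$, up to few choices. Let $r$ be the least of these numbers over all $T$. The rounding of $\omega$ at scale $r$ is determined in this sense by some $W_T$. So it is closed under $x$ and the slices, and it is a function of $X$. It therefore has zero entropy over the top closure.

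Let $c$ be the rounding of $\omega$ at scale $r\rho$. Its entropy is at most $K\varepsilon$, and so
\[\sum_TI(c;W_{\rho T}\mid W_T)\le K^2\varepsilon.\]
We may thus ignore the windows with $I(c;W_{\rho T}\mid W_T)>\varepsilon^{3/2}$. It remains to prove that the others have $g=o(\varepsilon)$. If not, rescale a sequence of counterexamples with unit $\varepsilon$. Then $c$ is independent of $W_{\rho T}$. Moreover $W_{\rho T}$ determines the normalized position of the unthickened point to within $\rho$, because the rounding at that scale is closed under the slices and the tube of length $\rho T$.

We verify the hypothesis of Proposition~\ref{prop:crit}. Let $\Omega'$ be a neighbor over $M\ne X$. Let $V_0$ be the closure on $(\Omega,\Omega')$ of the moves $X$, $X'$ and $W_0$. It is tight, by the remark after Lemma~\ref{lem:closure}. It is closed under $M$, because $W_0$ is. Only fullness remains.

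Let $\hat x$ be the normalized position of $x^{\sigma^*}$ plus a generic vector of length $\rho$. The unthickened points of $\Omega$ and $\Omega'$ are within $\rho$ of each other. So over $V_0$, the point $\hat x$ is full in tubes of radius $\rho$ around translates of both $X$ and $X'$. It is also full over the slice of $W_0$. As $V_0$ is closed under $W_0$, which is part of $W_{\rho T}$, the variable $c$ is independent of $(\hat x,V_0)$.

In the chart of $B_T$, replace $P_2$ by the $y$-component of a fixed copy of $X$; this is a bounded shear. The normalized $y$-component of $X$ then has degree at most $j$, and $c$ determines its leading coefficient to within $\rho$. Proposition~\ref{prop:rigid}(I) applies with $\mathrm P(j-1)$. By~\eqref{eq:tubeslice}, the variable it produces is closed under $X$, $X'$ and $W_0$. So $\hat x$ is full over $V_0$, and hence so is $x^{\sigma^*}$. Proposition~\ref{prop:crit} gives $g=0$, a contradiction.
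\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:J}]
Replace the cells by boxes of bounded degree, and exchange each box for a tube over $t$ and a slice. Apply Proposition~\ref{prop:rigid}(I) with $c$ trivial, using Proposition~\ref{prop:deg}. By~\eqref{eq:tubeslice}, the resulting variable is closed under the boxes. This completes the induction on $d$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\begin{proof}
After passing to a positive proportion of the tubes and adjusting constants, straight tubes are neighborhoods of graphs over $t=x_1$. So it suffices to treat graphs of degree at most $D_0$. Suppose that the theorem fails for some $\varepsilon$. Then there is a counterexample with $\eta$ and $\delta$ infinitesimal. Take $\lambda=1/\delta$, use constant sequences, and put $\T$ and $Y$ in the base. The axioms, applied to a ball, give $\br{\#\T}<\infty$.

Choose a pair $\Omega=(x,T)$ with $x\in Y(T)$ of maximal dimension. Then $H(T)=\br{\#\T}$, and $x$ is full in $T$. Let $W$ be the closure of the moves $x$ and $T$. By Theorem~\ref{thm:J} and Lemma~\ref{lem:alg}, $x$ is full over $W$ in the set $S_0$ given by~\eqref{eq:hull}. The complexity of $S_0$ is bounded in terms of $n$ and $D_0$.

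By Lemma~\ref{lem:cell}(b), $S_0$ contains a subtube of $T$ of radius $\delta'\approx\delta$, over an interval of length $\approx1$. Adjoin this interval and $\delta'$ to $W$, at no cost in information. In particular $\tau_1=0$, so every section $\{t=\text{const}\}$ of $S_0$ has measure $\lesssim|S_0|$.

Consider all curves of degree at most $D_0$ whose $\delta'$-tubes over this interval lie in $S_0$. By Lemma~\ref{lem:KR}, the union of their full-length $\delta'$-tubes has measure $\lesssim|S_0|$. So does its $C\delta$-neighborhood $S$, by a covering argument. The set $S$ contains $T$ and is definable over $W$. By quantifier elimination its complexity is at most some $E=E(n,D_0)$. The axioms now give
\[H(T\mid W)\le\br{K|S_0|\delta^{1-n}}.\]
Since $W$ is closed under both moves, $I(x;W)=I(\Omega;W)=I(T;W)$. Therefore
\[\br{|\textstyle\bigcup_TY(T)|}\ge h(x)=\br{|S_0|}+H(T)-H(T\mid W)\ge\br{K^{-1}\delta^{n-1}\#\T}.\]
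This contradicts the choice of the counterexample.
\end{proof}

\end{document}
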